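# Beating 4/3 for 3-Dimensional Matching and k/2 for Weighted k-Set Packing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(4/3-\delta)$-approximation for 3-Dimensional Matching, for an absolute constant $\delta>0$. The previous best ratio, $4/3+\varepsilon$, dates from 2013. More generally, for every $k\ge3$ we obtain a ratio strictly below $(k+1)/3$ for unweighted $k$-Set Packing and strictly below $k/2$ for weighted $k$-Set Packing. Both values are known barriers for local search. The proofs rest on one principle: if local search repeatedly does no better than its worst-case guarantee, its outputs can be combined into a fractional packing with small codegrees, from which a Rödl nibble produces a better packing.

## 1. Introduction

An instance of *$k$-Set Packing* is a family $\mathcal F$ of nonempty sets of size at most $k$, with positive rational weights $w$. A *packing* is a subfamily of pairwise disjoint sets. The goal is to find a packing of maximum weight $\mathrm{OPT}$. Karp's 3-Dimensional Matching problem is a special case of unweighted 3-Set Packing. Throughout, $k\ge3$ is a constant.

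### Previous results

**Unit weights.** Hurkens and Schrijver [HS] obtained the ratio $k/2+\varepsilon$. Cygan [C], and also Fürer and Yu [FY], improved this to $(k+1)/3+\varepsilon$ using exchanges of logarithmic size. Even exchanges of size $O(n^{1/5})$ cannot beat $(k+1)/3$ [FY]. Neuwohner [N3] extended the ratio $4/3+\varepsilon$ to *2-3-Set Packing*, in which triples have weight 2 and pairs have weight 1.

**General weights.** Berman [B] obtained $(k+1)/2+\varepsilon$. Neuwohner [N1] showed that logarithmic-size exchanges guided by a fixed power of the weights cannot beat $k/2$. For $k=3$, the ratio was improved to $1.786$ by Thiery and Ward [TW], to $1.6908$ by Tong and Xu [TX], and most recently to $3/2+\varepsilon$ by Wang, Yu and Yu [WYY].

**Large $k$.** Both barriers have been passed asymptotically. Following [N2, ST, TZ], Hajiaghayi and Mittal [HM] and Hu, Ma, Wu, Zhang and Chen [H+] showed that the optimal ratio is $(1/4+o(1))k$ under standard complexity assumptions. These results do not improve the case $k=3$. There the best known ratios remain $4/3+\varepsilon$ for unit weights and $3/2+\varepsilon$ for general weights.

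### New results

We pass both barriers for every $k\ge3$. Call an instance *two-weight* if each set is either

- *heavy*, with weight 2 and size at most $k$, or
- *light*, with weight 1 and size at most $(k+1)/2$.

After scaling, this class contains all unweighted instances. For $k=3$ it also contains 2-3-Set Packing.

**Theorem 1.** For every $k\ge3$ there is $\delta_k>0$ such that two-weight $k$-Set Packing has a deterministic polynomial-time $\big(\frac{k+1}3-\delta_k\big)$-approximation. In particular, 3-Dimensional Matching, unweighted 3-Set Packing and 2-3-Set Packing have a $(4/3-\delta_3)$-approximation.

**Theorem 2.** For every $k\ge3$ there is $\delta'_k>0$ such that weighted $k$-Set Packing has a deterministic polynomial-time $\big(\frac k2-\delta_k'\big)$-approximation.

The constants are extremely small and we have not optimized them (see Section 7). The point of the theorems is that neither barrier is the approximation threshold for any $k$, including $k=3$. For large $k$, the ratios in [HM, H+] are better.

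### The idea

Local search attains its worst case only when its sets meet the optimal sets almost exclusively in single elements. So if the output $A$ is no better than promised, we can delete every set that shares two elements with a member of $A$, and the optimum barely changes.

Repeating this $m$ times gives $m$ packings, each of nearly the promised value, such that no pair of elements is used twice. Their average is a fractional packing with codegrees at most $1/m$. Such a fractional packing can be rounded almost without loss.

It is also robust. If a random $\eta$-fraction of the elements is removed, it can be rescaled so that it loses only about an $\eta$-fraction of its value, whereas an integral packing can lose about $k\eta$. We use the removed elements for an $\eta$-fraction of an optimal LP solution, which is worth more than what was lost.

## 2. Stability

Let $V$ be the ground set, and assume $n=|V|\ge2$. For a packing $A$ and a family $P$, let $N_A(P)$ be the set of members of $A$ that meet some member of $P$. Write $d_A(b)=|N_A(\{b\})|$.

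The *conflict graph* $\Gamma$ of two packings $A,B$ is the simple bipartite graph that joins $a\in A$ to $b\in B$ when $a\cap b\ne\emptyset$. A set belonging to both packings has a node on each side. All degrees in $\Gamma$ are at most $k$. The *overlap* of $B$ with $A$ is
$$B[A]=\{b\in B:\ |a\cap b|\ge2\text{ for some }a\in A\}.$$

**Definition.** Let $\alpha\in(0,1)$ be rational, and consider a class of instances that is closed under deleting sets. The class is *$\alpha$-stable* if for every $\sigma\in(0,1)$ there are $\delta(\sigma)>0$ and a deterministic polynomial-time algorithm with the following property. It outputs a list of packings such that, for every optimal packing $B$, some listed $A$ satisfies

- **(a)** $w(A)\ge(\alpha+\delta(\sigma))\mathrm{OPT}$, or
- **(b)** $w(A)\ge(\alpha-\sigma)\mathrm{OPT}$ and $w(B[A])\le\sigma\,\mathrm{OPT}$.

**Theorem 3.** For every $\alpha$-stable class there are $\delta>0$ and a deterministic polynomial-time algorithm that finds a packing of weight at least $(\alpha+\delta)\mathrm{OPT}$.

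Sections 3 and 4 prove Theorem 3. Section 5 shows that two-weight instances are $\frac3{k+1}$-stable, and Section 6 shows that arbitrary instances are $\frac2k$-stable. Theorems 1 and 2 follow. All numerical parameters below are taken to be rational.

## 3. Spread fractional packings

A *fractional packing* is a vector $z\in\mathbb Q_{\ge0}^{\mathcal F}$ with $\sum_{e\ni v}z_e\le1$ for all $v\in V$. Its weight is $w(z)=\sum_e w(e)z_e$. It is *$\gamma$-spread* if
$$z(uv):=\sum_{e\supseteq\{u,v\}}z_e\le\gamma\qquad\text{for all }u\ne v.$$

The next lemma is one step of Rödl's nibble [R]. For our purpose it is essential that the step may sample from an arbitrary fractional packing $x$. Only $z$ has to be spread.

**Lemma 4.** Let $0<\eta\le\frac1{2k}$, $\lambda\in[0,1]$ and $\gamma\le\eta^4/(9k^3)$. Let $x,z$ be fractional packings, with $z$ being $\gamma$-spread. In deterministic polynomial time one can find a packing $T\subseteq\operatorname{supp}x$ and a fractional packing $z'\le z/(1-k\eta)$, supported on sets disjoint from all members of $T$, such that
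$$w(T)+\lambda w(z')\ \ge\ (\eta-k\eta^2)\,w(x)+\lambda(1-\eta-\eta^2)\,w(z).$$

*Proof.* **Construction.** Sample each $S\in\mathcal F$ independently with probability $\eta x_S$, and let $X_S$ be its indicator. Let $T$ consist of the sampled sets that meet no other sampled set. For $e\in\mathcal F$, let $I_e$ indicate that no sampled set meets $e$. Put
$$\pi_e=\mathbb E I_e=\prod_{S\cap e\ne\emptyset}(1-\eta x_S)\ge1-k\eta,\qquad Y_e=\frac{(1-\eta)I_e}{\pi_e},\qquad R_v=\sum_{f\ni v}z_fY_f .$$
Define
$$z'_e=\frac{z_eY_e}{\max\{1,\max_{v\in e}R_v\}}.$$
This is a fractional packing with the required support and upper bound. Since $1/t\ge1-(t-1)$ for $t\ge1$,
$$z'_e\ge z_eY_e\Big(1-\sum_{v\in e}(R_v-1)_+\Big).\tag{1}$$

**The overloads are small.** Fix $v\in e$. For sets $f,g\ni v$, let $\kappa(f,g)$ be the total $x$-value of the sets that avoid $v$ and meet both $f$ and $g$. Then $\eta\kappa(f,g)\le\eta k\le1/2$. For fixed $f$,
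$$\sum_{g\ni v}z_g\,\kappa(f,g)\le\sum_{S\not\ni v,\ S\cap f\ne\emptyset}x_S\sum_{u\in S}z(uv)\le k^2\gamma.\tag{2}$$

Write $\mathbb E'$ for expectation conditioned on $I_e=1$. We use $\prod_i(1-t_i)\ge1-\sum_i t_i$, and $1/(1-t)\le1+2t$ for $0\le t\le1/2$. For $f\ni v$,
$$\mathbb E'Y_f=(1-\eta)\prod_{S\text{ meets }e\text{ and }f}(1-\eta x_S)^{-1}\le1+2\eta\kappa(e,f)\le2,$$
because the sets through $v$ contribute at most $1/(1-\eta)$ to the product. For $f,g\ni v$, possibly equal,
$$\mathbb E'[Y_fY_g]=\mathbb E'Y_f\cdot\mathbb E'Y_g\prod_{S\text{ meets }f\text{ and }g\text{ but not }e}(1-\eta x_S)^{-1}.$$
So the conditional covariance of $Y_f$ and $Y_g$ is at most $8\eta\kappa(f,g)$.

Let $\tau=\eta^2/(3k)$, so that $k\gamma\le\tau^2$. By (2),
$$\mu_{e,v}:=\mathbb E'R_v\le1+2\eta k^2\gamma\le1+\tau,\qquad \mathbb E'(R_v-\mu_{e,v})^2\le8\eta k^2\gamma\le4\tau^2 .$$
Since $t_+\le\tau+t^2/(4\tau)$ for all real $t$,
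$$(R_v-1)_+\le Q_{e,v}:=2\tau+\frac{(R_v-\mu_{e,v})^2}{4\tau},\qquad\text{and}\qquad \mathbb E'Q_{e,v}\le3\tau=\frac{\eta^2}k.$$

**Conclusion.** By (1), $w(T)+\lambda w(z')$ is always at least
$$\Phi=\sum_S w(S)X_S\Big(1-\sum_{S'\ne S,\ S'\cap S\ne\emptyset}X_{S'}\Big)+\lambda\sum_e w(e)z_eY_e\Big(1-\sum_{v\in e}Q_{e,v}\Big).$$
The estimates above give
$$\mathbb E\Phi\ge\eta(1-k\eta)w(x)+\lambda(1-\eta)(1-\eta^2)w(z),$$
which is at least the claimed bound.

The variable $\Phi$ is a linear combination of polynomially many terms. Each term is a product of at most two variables $X_S$ or of at most three variables $I_e$. Its expectation can be computed exactly after any of the $X_S$ have been fixed. The method of conditional expectations therefore finds an outcome with $\Phi\ge\mathbb E\Phi$. ∎

Iterating the lemma gives an algorithmic form of the fractional Frankl–Rödl–Pippenger theorem (see Kahn [K]).

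**Corollary 5.** For every $\theta\in(0,1)$ there is $\gamma(\theta)>0$ such that any $\gamma(\theta)$-spread fractional packing $z$ can be rounded, in deterministic polynomial time, to a packing in $\operatorname{supp}z$ of weight at least $(1-\theta)w(z)$.

*Proof.* Let $\eta=\theta/(2k+2)$, and put
$$\gamma_t=(1-k\eta)^t\frac{\eta^4}{9k^3},\qquad\lambda_t=\big(1-(k+1)\eta\big)\big(1-(1-\eta)^t\big).$$
We show by induction that a $\gamma_t$-spread $z$ can be rounded to weight at least $\lambda_tw(z)$. This is trivial for $t=0$.

If $z$ is $\gamma_{t+1}$-spread, apply Lemma 4 with $x=z$ and $\lambda=\lambda_t$. Then round the $\gamma_t$-spread vector $z'$ and add $T$. The resulting weight is at least
$$\big(\eta-(k+1)\eta^2+(1-\eta)\lambda_t\big)w(z)=\lambda_{t+1}w(z).$$
Finally choose $t$ with $(1-\eta)^t\le\theta/2$, so that $\lambda_t\ge1-\theta$. Since $t$ is constant, the running time and all bit lengths are polynomial. ∎

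**Proposition 6.** Let $\alpha\in(0,1)$ and $\theta=(1-\alpha)^2/(16(k+1))$. There is an integer $m$ with the following property. Given a $\frac1m$-spread fractional packing $z$ with $w(z)\ge(\alpha-\theta)\mathrm{OPT}$, one can find a packing of weight at least $(\alpha+2\theta)\mathrm{OPT}$ in deterministic polynomial time.

*Proof.* Compute a maximum-weight fractional packing $x$ by linear programming. Then $w(x)\ge\mathrm{OPT}$. Put $\eta=(1-\alpha)/(2k+2)$, and choose $m$ with
$$1/m\le\min\{\eta^4/(9k^3),\ \gamma(\theta)/2\}.$$
Apply Lemma 4 with $\lambda=1-\theta$. Since $z'\le2z$, we can round $z'$ by Corollary 5 and add $T$. The resulting weight, divided by $\mathrm{OPT}$, is at least
$$\eta-k\eta^2+(1-\theta)(1-\eta-\eta^2)(\alpha-\theta)\ \ge\ \alpha+\eta(1-\alpha)-(k+1)\eta^2-2\theta\ =\ \alpha+2\theta.\qquad∎$$

## 4. Proof of Theorem 3

Take $\theta$ and $m$ from Proposition 6. We may assume $\delta(\sigma)\le\sigma$. Define constants backwards by
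$$\sigma_m=\theta/2,\qquad\beta_i=\delta(\sigma_i),\qquad\sigma_{i-1}=\beta_i/4.$$
Then $\sigma_{i-1}\le\sigma_i/4$, and hence $\sum_{j<i}\sigma_j\le\beta_i/3$.

**Algorithm.** Start with $\mathcal F_1=\mathcal F$. For $i=1,\dots,m$:

1. Run the stability algorithm on $\mathcal F_i$ with parameter $\sigma_i$, and branch over all packings $A_i$ in its list.
2. Obtain $\mathcal F_{i+1}$ from $\mathcal F_i$ by deleting every set that has at least two elements in common with some member of $A_i$.

At the end of each branch, run the algorithm of Proposition 6 on the original instance with $z=\frac1m\sum_i\mathbf 1_{A_i}$. Return the heaviest packing seen.

Since $m$ is constant, there are polynomially many branches. If a pair of elements lies in a member of $A_i$, then it lies in no set of $\mathcal F_{i+1}$. Hence $z$ is always $\frac1m$-spread.

**Analysis.** Follow a branch in which each $A_i$ satisfies (a) or (b) for some optimal packing $B_i$ of $\mathcal F_i$. The packing $B_i\setminus B_i[A_i]$ survives in $\mathcal F_{i+1}$. So if (b) holds in all rounds before $i$, then
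$$\mathrm{OPT}(\mathcal F_i)\ge\Big(1-\sum_{j<i}\sigma_j\Big)\mathrm{OPT}\ge(1-\beta_i/3)\,\mathrm{OPT}.$$

Suppose (a) holds in some round, and let $i$ be the first such round. Then
$$w(A_i)\ge(\alpha+\beta_i)(1-\beta_i/3)\,\mathrm{OPT}\ge(\alpha+\beta_i/3)\,\mathrm{OPT}.$$

Otherwise (b) always holds, and $w(A_i)\ge(\alpha-2\sigma_i)\mathrm{OPT}\ge(\alpha-\theta)\mathrm{OPT}$ for every $i$. Proposition 6 then gives weight at least $(\alpha+2\theta)\mathrm{OPT}$.

In both cases the theorem holds with $\delta=\beta_1/3$. ∎

## 5. Two-weight instances are $3/(k+1)$-stable

We need the known local-search bound with an additional overlap term. We give a full proof. It builds on the tail changes of Fürer and Yu [FY], and on Neuwohner's tie-breaking rule and auxiliary graph for light sets [N3].

**Proposition 7.** For every integer $q\ge1$ there is a deterministic polynomial-time algorithm that, on a two-weight instance, finds a packing $A$ such that every packing $B$ satisfies
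$$(k+1)\,w(A)\ \ge\ 3w(B)+|B[A]|-\frac6q\big(|A|+|B|\big).\tag{3}$$

This implies stability with $\alpha=3/(k+1)$. Take $q=\lceil48/\sigma\rceil$ and $\delta(\sigma)=\sigma/(4k+4)$, and let $B$ be optimal. Since $|A|,|B|\le\mathrm{OPT}$, the error term in (3) is at most $\sigma\,\mathrm{OPT}/4$. Thus $w(A)\ge(\alpha-\sigma)\mathrm{OPT}$. If (a) fails, (3) also gives $w(B[A])\le2|B[A]|\le\sigma\,\mathrm{OPT}$.

A *binocular* is a multigraph with more edges than vertices. We use three standard facts.

- **(F1)** There is an absolute constant $c_0$ such that every multigraph with $\nu\ge2$ vertices and at least $(1+1/q)\nu$ edges contains a binocular with at most $c_0q\log\nu$ edges [BF].
- **(F2)** A minimal binocular consists either of three edge-disjoint paths between two vertices, or of two cycles joined by a possibly empty path (see [N3, Appendix A]).
- **(F3)** For $t=O(\log n)$, one can construct in deterministic polynomial time a family of maps $V\to\{1,\dots,t\}$ such that every subset of size at most $t$ is colored injectively by one of them [AYZ].

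### 5.1 The algorithm

Put
$$r=kq+2,\qquad M=(1+kr)^q,\qquad L=\max\{2rM,\lceil c_0q\rceil\}.$$
Give each heavy set the value $(2,1)$ and each light set the value $(1,0)$. Let $\operatorname{val}(P)$ be the sum of the values in $P$. Values are compared lexicographically.

A packing $P$ *improves* $A$ if $\operatorname{val}(P)>\operatorname{val}(N_A(P))$. Replacing $N_A(P)$ by $P$ then increases $\operatorname{val}(A)$, which can happen only $O(n^2)$ times.

A *link* between distinct heavy sets $a,a'\in A$ is a packing $P$ with $|P|\le L$ and
$$\operatorname{val}(P)\ge(2,1)+\operatorname{val}\big(N_A(P)\setminus\{a,a'\}\big).$$
The links are the edges of a multigraph of polynomial size on the heavy members of $A$. Call a binocular in this multigraph *good* if no two of its links use a common ground element. The union of the links of a good binocular improves $A$. To see this, sum the inequalities for its links and use that they outnumber their endpoints.

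Starting from $A=\emptyset$, the algorithm applies improvements until

- **(I)** no packing of size at most $L$ improves $A$, and
- **(II)** there is no good binocular with at most $L\log n$ links.

Condition (I) is tested by enumeration. For (II), take the colorings from (F3) with $t=\lceil kL^2\log n\rceil$. For each coloring, all heavy $a,a'\in A$ and each color set $C$, use dynamic programming to find an $a$–$a'$ walk whose links have pairwise disjoint color sets with union $C$, if one exists. The table has polynomial size.

Then search the table for three walks with disjoint color sets that form one of two patterns:

- three nonempty $a$–$a'$ walks;
- an $a$–$a'$ walk together with nonempty closed walks at $a$ and at $a'$, where $a=a'$ is allowed.

Either pattern is a good binocular, so it gives an improvement. By (F2) and (F3), we find one whenever (II) fails.

### 5.2 Peeling neutral exchanges

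Let $A$ be the output, let $B$ be any packing, and let $\Gamma$ be their conflict graph. For the analysis only, we *peel* nodes of $\Gamma$ in rounds. The peeled nodes are partitioned into *groups* $(Q,U)$ with $Q\subseteq B$ and $U\subseteq A$. Each group designates at most one edge from $U$ to $B\setminus Q$ as its *pointer*.

An edge at an unpeeled $b\in B$ is *live* if its other end is unpeeled. It is *stray* if it is neither live nor a pointer. For a family $P$ of unpeeled members of $B$, let $N^\circ(P)$ be its set of unpeeled neighbors. Call $P$ *ready* if

- $1\le|P|\le r$ and no member of $P$ has a stray edge,
- $P\cup N^\circ(P)$ induces a connected subgraph of $\Gamma$, and
- $\operatorname{val}(P)=\operatorname{val}(N^\circ(P))$.

In each round, choose a maximal collection of pairwise disjoint ready families, and let $Z$ be its union. If $|Z|\le|B|/q$, stop. Otherwise peel the group $(Q,N^\circ(Q))$ for every $Q$ in the collection. If a new group $(Q,U)$ has an edge from $U$ to $B\setminus Q$, make one such edge its pointer. Fewer than $q$ rounds are completed.

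We maintain the following invariant.

> The groups are disjoint. For each group $(Q,U)$, every edge at $Q$ either goes to $U$ or is the pointer of a group from an earlier round.

Suppose the invariant holds at some stage. For an unpeeled family $P\subseteq B$, form its *closure* $\overline P$ as follows. Start from $P$, and repeatedly add $Q$ whenever $(Q,U)$ is a group and the current family has a neighbor in $U$. Each set is adjacent to at most $k$ groups, and each group is adjacent through $Q$ only to earlier groups. Hence $|\overline P|\le M|P|$. Every group has $\operatorname{val}(Q)=\operatorname{val}(U)$, so
$$\operatorname{val}(\overline P)\ge\operatorname{val}(P)+\operatorname{val}\big(N_A(\overline P)\setminus N^\circ(P)\big).\tag{4}$$
Together with (I), this gives
$$\operatorname{val}(P)\le\operatorname{val}(N^\circ(P))\qquad\text{for every unpeeled }P\subseteq B\text{ with }|P|\le2r.\tag{5}$$

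In particular, two disjoint ready families have disjoint sets $N^\circ$, since otherwise their union would violate (5). Thus the next round preserves the invariant.

From now on, consider the final stage. Let $B^{\rm p}$ be the peeled part of $B$, and put $B^\circ=B\setminus(B^{\rm p}\cup Z)$. We record two facts.

- **(P1)** No subfamily of $B^\circ$ is ready. This follows from the maximality of the last collection.
- **(P2)** Distinct members of $B^\circ$ that have no stray edges have disjoint closures. Indeed, a group enters the closure of such a member $b$ only if following pointers from that group leads to $b$, and each group has at most one pointer.

### 5.3 Counting edges

Let $H$ be the set of unpeeled heavy members of $A$. For $b\in B^\circ$, let $e(b)$ be its number of live or stray edges. We claim that
$$3w(B^{\rm p})+2\sum_{b\in B^\circ}e(b)+2|H|+|B[A]|\ \le\ (k+1)\,w(A).\tag{6}$$

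For $a\in A$, let $t(a)$ be the number of $b\in B$ with $|a\cap b|\ge2$. Then
$$|B[A]|\le\sum_at(a),\qquad \deg(a)\le|a|-t(a),\qquad t(a)\le\lfloor k/2\rfloor\le k-2.$$
The size bounds for heavy and light sets give
$$2\deg(a)+2\cdot\mathbf 1[a\text{ heavy}]+t(a)\le(k+1)w(a).\tag{7}$$
Summed over the unpeeled $a$, inequality (7) accounts for the live edges, for $2|H|$, and for the terms $t(a)$ of these sets.

It remains to show that a group $(Q,U)$ with $s$ stray edges at $U$ satisfies
$$3w(U)+2s+\sum_{a\in U}t(a)\le(k+1)w(U),$$
since $w(Q)=w(U)$. If $s=0$, this follows from $t(a)\le k-2$.

If $s>0$, the group has a pointer. Equality of values gives $|Q|=|U|$, so connectivity gives at least $2|U|-1$ edges inside the group. Hence $s\le\sum_{a\in U}(\deg(a)-2)$. The required inequality now follows from (7), because $3w(a)-4\le2\cdot\mathbf 1[a\text{ heavy}]$. This proves (6).

### 5.4 Bounding the deficits

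Define the *deficit* of $b\in B^\circ$ by $D(b)=(3w(b)-2e(b))_+$. We claim that
$$\sum_{b\in B^\circ}D(b)\le(2+6/q)\,|H|.\tag{8}$$

Suppose $D(b)>0$. If $b$ is light, then $e(b)\le1$. By (5), $b$ has a live edge, and by (P1) that edge goes to $H$. If $b$ is heavy, then $e(b)\le2$. Since $(2,0)<(2,1)$, inequality (5) gives $b$ a neighbor in $H$. By (P1), it has a second live or stray edge.

There are therefore four types, listed below. The *net value* of $b$ is its value minus the value of its unpeeled light neighbors.

| Type | $b$ | Live and stray edges | Deficit | Net value |
|---|---|---|---|---|
| 0 | heavy | two to $H$ | 2 | $(2,1)$ |
| 1 | light | one to $H$ | 1 | $(1,0)$ |
| 2 | heavy | one to $H$, one live edge to a light set | 2 | $(1,1)$ |
| 3 | heavy | one to $H$, one stray | 2 | $(2,1)$ |

Form a multigraph $J$ on $H$ whose edges are the sets of type 0. Its maximum degree is at most $k$. Regard each set of type 1, 2 or 3 as a *mark* on its neighbor in $H$.

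**A subtree of $J$ with at most $kq$ vertices carries marks of total deficit at most 2.** Suppose not. Then we can select either three marks of type 1, or two marks of which at least one has type 2 or 3. Let $P$ consist of the selected marks and the edges of the subtree. Then $|P|\le r$, and
$$\operatorname{val}(P)-\operatorname{val}(N^\circ(P))\ge(\text{sum of the net values of the selected marks})-(2,1).$$
The right side is positive, contradicting (5), unless we selected one mark of type 1 and one of type 2. In that case $P$ is ready, contradicting (P1).

Now consider a component of $J$ with $\nu$ vertices.

*Case $\nu\le q$.* If the component is a tree, its edges and marks have total deficit at most $2(\nu-1)+2$. Otherwise take a spanning tree and one more edge. Adding any further edge or mark would violate (5). So the component has exactly $\nu$ edges and no marks. In both cases its deficit is at most $2\nu$.

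*Case $\nu>q$.* By (4), the closure of a set of type 0 is a link between its two neighbors in $H$. By (P2), these links are disjoint subfamilies of the packing $B$, so they share no ground element. By (II) and (F1), the component has at most $(1+1/q)\nu$ edges.

To bound its marks, root a spanning tree and repeatedly cut off a minimal rooted subtree with at least $q$ vertices. This partitions the tree into at most $\nu/q+1\le2\nu/q$ subtrees, each with at most $kq$ vertices. The marks therefore have total deficit at most $4\nu/q$. The component has total deficit at most $(2+6/q)\nu$.

This proves (8). Finally,
$$3w(B)\le3w(B^{\rm p})+6|Z|+\sum_{b\in B^\circ}\big(2e(b)+D(b)\big).$$
Substituting (6), (8), $|Z|\le|B|/q$ and $|H|\le|A|$ gives (3). This proves Proposition 7 and, with Theorem 3, Theorem 1. ∎

## 6. Weighted instances are $2/k$-stable

Put $\alpha=2/k$. We maintain many packings at once, so that each element is covered by at most about an $\alpha$-fraction of them. Then every set, whatever its weight, meets on average at most about two members of a packing. This makes constant-size exchanges effective.

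Let $c=1/3$ if $k=3$, and $c=2/k$ if $k\ge4$. Define the affine function
$$p(d)=\alpha+c\,(2-d).$$
Then $p(0)\le2$, $p(1)\le1$ and $p(2)=2/k$. For $k=3$ we have $p(3)=1/3$. For $k\ge4$ we have $p(d)\le0$ whenever $d\ge3$.

### 6.1 An exchange lemma

**Lemma 8.** For every $\varepsilon>0$ there is $L$ such that the following holds for all packings $A,B$ and all weights $u\ge0$. There are disjoint subfamilies $P_1,P_2,\ldots$ of $B$, each of size at most $L$, whose neighborhoods $N_A(P_i)$ are pairwise disjoint and which satisfy
$$\sum_iu(P_i)\ge\sum_{b\in B}\min\{1,p(d_A(b))\}\,u(b)-\varepsilon u(B).$$

*Proof.* Let $s=\lceil2/\varepsilon\rceil$ and $L=2k^{2s}$. We delete nodes of $B$ from the conflict graph until all components are small. The $P_i$ will be the $B$-parts of these components.

If $k\ge4$, first delete all $b$ of degree at least 3. Keep every component with at most $s$ members of $B$ whole. From every other component delete a member of $B$ of least $u$-weight. This costs at most $u(B)/s$. Let $\Gamma'$ be what remains of these larger components. Each component of $\Gamma'$ contains a node of $A$ of degree at most $k-1$, namely a neighbor of the deleted node. Root a spanning tree there.

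**Coloring.** We color the edges of $\Gamma'$ with $k$ colors so that

- the edges at each $a\in A$ have distinct colors;
- the two edges at each $b$ of degree 2 have distinct colors;
- two of the edges at each $b$ of degree 3 have the same color (this case arises only for $k=3$).

The condition at $b$ matters only when its last edge is colored, and then it forbids at most one color.

Process the nodes of $A$ with descendants before ancestors. At each node $a$, color all its edges, taking the edge to its parent last. There are at most $k-1$ non-parent edges. Each has at most $k-2$ colors forbidden at $a$ and at most one forbidden at its other end. The parent edge $ab$ has at most $k-1$ colors forbidden at $a$. It has none forbidden at $b$, because the edge from $b$ to its own parent is still uncolored. So a color is always available.

**Selection.** Choose a color $j$ uniformly at random. Keep a node $b$ of $\Gamma'$ if at most one of its edges has a color other than $j$. This happens with probability $1$, $2/k$ or $1/3$ when its degree is $1$, $2$ or $3$, respectively. In each case the probability is at least $p(d_A(b))$.

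Orient the remaining edges of color $j$ from $A$ to $B$, and all other remaining edges from $B$ to $A$. Every node has outdegree at most 1. Hence each component is a spanning tree plus at most one edge.

Root each of these trees in $A$. Choose $i\in\{0,\dots,s-1\}$ uniformly, and delete all nodes whose depth is congruent to $2i+1$ modulo $2s$. These nodes lie in $B$, and their expected weight is at most $u(B)/s$. Each tree falls into pieces with at most $k^{2s}$ nodes, and the extra edge joins at most two pieces. Thus all components have at most $L$ nodes. The required inequality holds in expectation, and hence for some outcome. ∎

The next lemma uses the greedy recovery of gains from [TX, WYY].

**Lemma 9.** For every $\varepsilon>0$ there are $K=K(\varepsilon)\ge1$ and a deterministic polynomial-time algorithm with the following property. Given weights $u\ge0$ and a packing $A$, it finds a packing $A^+$ such that every packing $B$ satisfies
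$$\sum_{b\in B}p(d_A(b))\,u(b)\le u(A)+K\big(u(A^+)-u(A)\big)+\varepsilon u(B).\tag{9}$$

*Proof.* Take $L$ from Lemma 8. The *gain* of a packing $P$ is $u(P)-u(N_A(P))$. Scan all packings of size at most $L$ with positive gain, in order of decreasing gain. Accept a packing if it shares no ground element with a previously accepted one. Obtain $A^+$ by inserting all accepted sets into $A$ and removing their neighbors. If the accepted gains sum to $G$, then $u(A^+)-u(A)\ge G$.

Consider any disjoint subfamilies of $B$, each of size at most $L$. Each one with positive gain shares an element with an accepted packing of at least the same gain. An accepted packing has at most $kL$ elements, so it meets at most $kL$ of these subfamilies. Their gains therefore sum to at most $kLG$.

Applied to the families in Lemma 8, this gives $\sum_iu(P_i)\le u(A)+kLG$. Applied to the singletons $\{b\}$ with $d_A(b)=0$, it shows that these sets have total weight at most $kLG$. Since $p(d)\le\min\{1,p(d)\}+\mathbf 1[d=0]$, inequality (9) follows with $K=2kL$. ∎

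### 6.2 Local search with bounded loads

For a list of packings, let $\mathbb E$ and $\Pr$ refer to a uniformly random member $A$ of the list. The *load* $\ell_v$ is the probability that $A$ covers $v$.

Suppose all loads are at most $\alpha+\varepsilon$. The degree $d_A(b)$ is at most the number of elements of $b$ covered by $A$, and is smaller by at least one if $b\in B[A]$. Since $k\alpha=2$ and $ck\le2$, every $b$ in a packing $B$ satisfies
$$\mathbb E\,p(d_A(b))\ge\alpha-2\varepsilon+c\Pr\big[b\in B[A]\big].\tag{10}$$

**Lemma 10.** For every $0<\varepsilon\le\alpha/3$, one can find in deterministic polynomial time a list of packings with all loads at most $\alpha+\varepsilon$ and with $\mathbb E\,w(A)\ge(\alpha-4\varepsilon)\mathrm{OPT}$.

*Proof.* Assume $\mathcal F\ne\emptyset$, and scale the largest weight to 1. Then $1\le\mathrm{OPT}\le n$. Put
$$K=K(\varepsilon),\qquad\Lambda=2n/\varepsilon^2,\qquad N=\lceil\Lambda nK/\varepsilon\rceil.$$
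Start with a list of $N$ empty packings, and consider the potential
$$\Psi=\mathbb E\,w(A)-\frac\Lambda2\sum_v(\ell_v-\alpha)_+^2 .$$
Define prices $y_v=\Lambda(\ell_v-\alpha)_+$ and reduced weights $u(S)=w(S)-\sum_{v\in S}y_v$. Let $u_+(S)=\max\{u(S),0\}$.

For each listed $A$, apply Lemma 9 with weights $u_+$. Obtain $A'$ from $A^+$ by dropping the sets of negative reduced weight, so that $u(A')=u_+(A^+)$. If some listed $A$ has $u(A')-u(A)>\varepsilon/K$, replace that entry by $A'$, recompute the prices, and repeat.

A replacement changes each load by at most $1/N$. It therefore increases $\Psi$ by at least
$$\frac{u(A')-u(A)}N-\frac{\Lambda n}{2N^2}\ge\frac{\varepsilon}{2KN}.$$
The potential starts at 0 and never exceeds $n$, so the process stops after polynomially many steps. Moreover, $\Psi\ge0$ implies $(\ell_v-\alpha)_+^2\le2n/\Lambda=\varepsilon^2$. This is the load bound.

At termination, since $K\ge1$ and $u_+(A)\ge u(A)$, every listed $A$ satisfies
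$$u_+(A)+K\big(u_+(A^+)-u_+(A)\big)\le u(A)+K\big(u(A')-u(A)\big)\le u(A)+\varepsilon.$$
Let $B$ be optimal. Averaging (9) over the list and using (10) gives
$$\mathbb E\,u(A)\ge(\alpha-3\varepsilon)\,u_+(B)-\varepsilon.$$
We also have $y_v\ell_v\ge\alpha y_v$ for all $v$, and $u_+(B)+\sum_vy_v\ge w(B)$. Hence
$$\mathbb E\,w(A)=\mathbb E\,u(A)+\sum_vy_v\ell_v\ge(\alpha-3\varepsilon)\,w(B)-\varepsilon\ge(\alpha-4\varepsilon)\mathrm{OPT}.\qquad∎$$

Lemma 10 by itself gives ratios arbitrarily close to $k/2$ for every $k\ge3$.

### 6.3 Stability

Given $\sigma\in(0,1)$, put
$$\varepsilon_1=c\sigma/4,\qquad K_1=K(\varepsilon_1),\qquad\delta(\sigma)=\varepsilon=\frac{c\sigma}{32K_1}.$$
Compute the list of Lemma 10 with accuracy $\varepsilon$. For each member $A$, compute $A^+$ by Lemma 9 with the original weights $w$ and accuracy $\varepsilon_1$. Output all the packings $A$ and $A^+$.

Suppose none of them satisfies (a). Then all have weight below $(\alpha+\varepsilon)\mathrm{OPT}$, so
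$$\mathbb E\big[w(A^+)-w(A)\big]\le5\varepsilon\,\mathrm{OPT}.$$
Let $B$ be optimal. Averaging (9) and using (10), now keeping the overlap term, gives
$$(\alpha-2\varepsilon)\mathrm{OPT}+c\,\mathbb E\,w(B[A])\le(\alpha+\varepsilon+5K_1\varepsilon+\varepsilon_1)\mathrm{OPT}.$$
Thus $\mathbb E\,w(B[A])\le(8K_1\varepsilon+\varepsilon_1)\mathrm{OPT}/c=\sigma\,\mathrm{OPT}/2$. It follows that
$$\mathbb E\Big[w(B[A])+\big((\alpha+\varepsilon)\mathrm{OPT}-w(A)\big)\Big]\le(\sigma/2+5\varepsilon)\mathrm{OPT}\le\sigma\,\mathrm{OPT}.$$
Both summands are nonnegative. So for some listed $A$ both are at most $\sigma\,\mathrm{OPT}$, and this $A$ satisfies (b).

Weighted instances are therefore $2/k$-stable. With Theorem 3, this proves Theorem 2. ∎

## 7. The size of the improvement

The losses in Section 4 compound over the $m$ rounds, so $\delta_k$ is exponentially small in $m$. For $k=3$ and $\alpha=3/4$ we have $\theta=2^{-10}$. Taking $\eta=2^{-13}$ and $t=2^{16}$ in Corollary 5 shows that $m=2^{96}$ suffices. With $\delta(\sigma)=\sigma/16$ from Section 5, Theorem 1 holds with $\delta_3=2^{-2^{100}}$.

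We do not obtain a numerically significant improvement over $4/3$, and this remains an open problem. It also remains open whether weighted 3-Set Packing can be approximated as well as the unweighted problem.
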